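\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}

\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\K}{\mathcal{K}}

\title{A Schwarz lemma for scalar curvature on K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Schwarz lemma bounds a K\"ahler metric from below in terms of its potential and a lower bound for its Ricci curvature. We prove that on every compact K\"ahler surface the Ricci curvature can be replaced by the scalar curvature. If the volume density is bounded in $L^p$, $p>1$, and the negative part of the scalar curvature is bounded in $L^q$, $q>2$, then the metric dominates a fixed K\"ahler metric. No upper curvature bound and no smallness are assumed. It follows that Gromov-Hausdorff limits of such metrics are homeomorphic to the surface, and that cscK metrics are stable among them. The estimate is false for $q=2$, and in all higher dimensions.
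\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $(X,\omega_0)$ be a compact K\"ahler manifold and let $\omega=\omega_0+\ddb\varphi$ be another K\"ahler metric. One of the basic a priori estimates of the subject is the Schwarz lemma of Chern-Lu and Yau \cite{Lu,YauSchwarz}: if $\varphi$ is bounded and $\Ric(\omega)\geq -K\omega$, then $\omega\geq c\,\omega_0$. How much of this survives when only the scalar curvature $S(\omega)$ is bounded below? Chen-Cheng \cite{CC} obtained pointwise control of $\omega$ from the entropy and a \emph{two-sided} bound for $S(\omega)$. On surfaces, Chen-Li-Wang-Zheng \cite{CLWZ} recently obtained it along the Calabi flow from a logarithmic improvement of the $L^2$ bound for $S(\omega)$, which is again two-sided.

The one-sided question is the relevant one for the convergence theory of scalar curvature. In Riemannian geometry a lower scalar curvature bound does not prevent distances from collapsing, as the examples of Lee-Topping \cite{LT} and the drawstrings of Kazaras-Xu \cite{KX} show. For K\"ahler metrics there are weak stability theorems near flat space, due to Chu-Lee \cite{ChuLee} and Klemmensen \cite{Kl}, and there are examples of Gromov-Hausdorff instability, due to Merkel \cite{Merkel}. An $L^p$ bound for the volume density is known to bound distances from above \cite{Li,GPSS1}, but these results give no bound from below.

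Here we answer the question, in every dimension, for metrics with $L^p$ volume density. The answer is positive exactly up to complex dimension two. For a surface $X$, write $S_-:=\max(-S,0)$ and let $\K(p,q,K)$ be the set of K\"ahler forms $\omega\in[\omega_0]$ with
$$
\int_X\Big(\frac{\omega^2}{\omega_0^2}\Big)^p\omega_0^2\leq K,\qquad \int_X S_-(\omega)^q\,\omega^2\leq K .
$$

\begin{thm}\label{main}
Let $(X,\omega_0)$ be a compact K\"ahler surface, and let $p>1$, $q>2$, $K>0$. There is $c=c(X,\omega_0,p,q,K)>0$ such that every $\omega\in\K(p,q,K)$ satisfies
$$
\omega\geq c\,\omega_0 .
$$
\end{thm}

\noindent The surface need not be projective, and $\omega$ need not be close to $\omega_0$ in any sense. There is no corresponding upper bound for $\omega$, as one sees by smoothing a cone point on one factor of a product of curves. Writing $d_\omega$ for the Riemannian distance, we deduce:

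\begin{cor}\label{cordist}
There are $C,\gamma>0$ such that $C^{-1}d_{\omega_0}\leq d_\omega\leq C d_{\omega_0}^{\gamma}$ for all $\omega\in\K(p,q,K)$. In particular, every Gromov-Hausdorff limit of such metrics is homeomorphic to $X$.
\end{cor}

\noindent Along a sequence with a smooth weak limit, the constant of Theorem \ref{main} tends to the optimal one:

\begin{thm}\label{sharp}
Suppose that $\omega_j\in\K(p,q,K)$ converge as currents to a K\"ahler form $\omega_\infty$. Then $\omega_j\geq(1-\epsilon_j)\,\omega_\infty$ for some $\epsilon_j\to0$, and $d_{\omega_j}\to d_{\omega_\infty}$ uniformly on $X\times X$.
\end{thm}

\noindent This gives a stability theorem for all constant scalar curvature K\"ahler (cscK) surfaces, whatever the sign of the curvature:

\begin{cor}\label{corcsck}
Suppose that $\omega_0$ has constant scalar curvature $\bar S$. If $\omega_j\in\K(p,q,K)$ and $\int_X(S(\omega_j)-\bar S)_-\,\omega_j^2\to0$, then $(X,\omega_j)\to(X,\omega_0)$ in the Gromov-Hausdorff topology.
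\end{cor}

\noindent Neither the dimension nor the range of $q$ can be improved:

\begin{prop}\label{fails}
Let $(X,\omega_0)$ be a compact K\"ahler manifold of dimension $n\geq2$ and $\xi\neq0$ a tangent vector. There are K\"ahler forms $\omega_j\in[\omega_0]$ converging to $\omega_0$ as currents, with $\omega_j^n/\omega_0^n$ bounded in every $L^p$, $p<\infty$, such that $|\xi|_{\omega_j}\to0$ and
\begin{enumerate}
\item[(a)] $S(\omega_j)\geq S(\omega_0)-1/j$ everywhere, if $n\geq3$;
\item[(b)] $\int_XS(\omega_j)^2\,\omega_j^2$ is bounded, if $n=2$.
\end{enumerate}
\end{prop}

\noindent Let us describe the proof of Theorem \ref{main}. We have to bound $|df|^2(x)$ for a holomorphic coordinate function $f$. The Bochner formula for $|df|^2$ contains the Ricci tensor, so we replace $|df|^2$ by a different function, which takes the same value at the given point $x$ and whose Bochner formula contains only $S$. It is provided by the following local statement.

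\begin{thm}\label{key}
On a K\"ahler surface, not necessarily compact, let $H>0$ be harmonic, $f$ holomorphic, and $\Psi$ a smooth $(2,0)$-form with $i\bar\partial\Psi=f\,\partial H\wedge\omega$. Then
$$
u:=H|f|^2+H^{-1}|\Psi|^2
$$
satisfies $\Delta\log u\geq -S_-$ wherever $u>0$.
\end{thm}

\noindent When $H$ is a Green function with pole at $x$ and $f(x)=0$, the function $u$ tends to $|df|^2(x)$ at $x$. Geometrically, $u$ is the squared norm of a holomorphic section of the rank two bundle that the Serre construction attaches to $x$. Its Hermitian metric is given by the 't~Hooft ansatz for instantons, compare \cite{AW,Atiyah}. To exploit Theorem \ref{key} we need a local maximum principle that is uniform over $\K(p,q,K)$. We derive it from a Sobolev inequality due to Guo-Phong-Song-Sturm \cite{GPSS2} and Guedj-T\^o \cite{GT}, together with a refinement of an integral estimate of Chen-Cheng \cite{CC}.

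\begin{rem}
\emph{Some hypothesis besides the curvature bound is needed in Theorem \ref{main}, as is shown by pulling back the Fubini-Study metric by automorphisms of $\mathbb P^2$. We do not know whether the $L^p$ bound can be weakened to a bound for the entropy.}
\end{rem}

\section{Proof}

\noindent In coordinates we write $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$, $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ and $S=-\Delta\log\det g$. For a real function $v$, a holomorphic function $f$ and a $(2,0)$-form we use the norms
$$
|\partial v|^2=g^{j\bar k}v_jv_{\bar k},\qquad |df|^2=g^{j\bar k}f_j\overline{f_k},\qquad |\psi\,dz^1\wedge dz^2|^2=\frac{|\psi|^2}{\det g}.
$$
On a surface, $2\ddb v\wedge\omega=\Delta v\,\omega^2$ and $2i\partial v\wedge\bar\partial v\wedge\omega=|\partial v|^2\omega^2$. We also have $\partial H\wedge\omega=i\,dz^1\wedge dz^2\wedge B$, where
\begin{equation}\label{defB}
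B=B_{\bar k}\,d\bar z^k,\qquad B_{\bar k}:=H_1g_{2\bar k}-H_2g_{1\bar k}.
\end{equation}
Thus $\bar\partial B=0$ exactly where $H$ is harmonic. For $\Psi=\psi\,dz^1\wedge dz^2$, the equation in Theorem \ref{key} reads $\bar\partial\psi=fB$.

For $\omega\in\K:=\K(p,q,K)$ we put
$$
\omega=\omega_0+\ddb\varphi,\quad\sup\varphi=0,\qquad \omega^2=e^F\omega_0^2,\qquad\tau:=\tr_\omega\omega_0 .
$$
The norm $\|\cdot\|_s$ is that of $L^s(\omega^2)$. Constants $C,c>0$ are independent of $\omega\in\K$. We use Ko{\l}odziej's theorem \cite{Kol}: a normalized potential whose Monge-Amp\`ere density is bounded in $L^{p'}(\omega_0^2)$, for some $p'>1$, is bounded in a H\"older space of $(X,\omega_0)$. In particular this applies to $\varphi$.

\subsection*{Proof of Theorem \ref{key}}

We compute at the centre of holomorphic normal coordinates, summing over repeated indices. At that point $\det g=1$, $d\det g=0$ and $\Delta(1/\det g)=S$. Moreover $(B_{\bar1},B_{\bar2})=(-H_2,H_1)$, so that
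$$
H_kB_{\bar k}=0,\qquad B_{\bar k}\overline{B_{\bar k}}=|\partial H|^2,\qquad \partial_kB_{\bar k}=0 .
$$
From $\psi_{\bar k}=fB_{\bar k}$ we get $\Delta\psi=f_kB_{\bar k}$ and $H_k\psi_{\bar k}=0$. Since $\Delta H=0$,
\begin{align*}
\Delta(H|f|^2)&=H|df|^2+2\mathrm{Re}(\bar ff_kH_{\bar k}),\\
\Delta\frac{|\Psi|^2}{H}&=\frac{S|\psi|^2+\psi_k\overline{\psi_k}+|f|^2|\partial H|^2+2\mathrm{Re}(\bar\psi f_kB_{\bar k})}{H}\\
&\qquad-\frac{2\mathrm{Re}(\bar\psi\psi_kH_{\bar k})}{H^2}+\frac{2|\psi|^2|\partial H|^2}{H^3}.
\end{align*}
Now set
$$
a_k:=f_k+\frac{fH_k}{H}+\frac{\psi\overline{B_{\bar k}}}{H^2},\qquad a'_k:=\psi_k-\frac{\psi H_k}{H}.
$$
Expanding the squares, and using $H_kB_{\bar k}=0$ once more, we find
$$
\Delta u=\frac{S|\psi|^2}{H}+H|a|^2+\frac{|a'|^2}{H},\qquad u_k=H\bar fa_k+\frac{\bar\psi a_k'}{H}.
$$
By Cauchy-Schwarz, $|\partial u|^2\leq u\,(H|a|^2+H^{-1}|a'|^2)$. Hence
$$
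\Delta\log u\geq \frac{S|\Psi|^2}{Hu}\geq-S_- . \qed
$$

\subsection*{Proof of Theorem \ref{main}}

We begin with three uniform estimates. The first is known \cite{GPSS2,GT}. We include its short proof, which uses the auxiliary Monge-Amp\`ere equation of Guo-Phong-Sturm \cite{GPS}.

\begin{lem}\label{sob}
Let $s>2$ and $1<r<2$.
\begin{enumerate}
\item[(i)] For every continuous $h\geq0$ with $\|h\|_s\leq1$ there is a smooth function $b$ with $\Delta b\geq h-C$, and $b$ is uniformly bounded in a H\"older space of $(X,\omega_0)$.
\item[(ii)] Every Lipschitz function $v$ satisfies $\|v^2\|_r\leq C\int_X(|\partial v|^2+v^2)\,\omega^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a smooth $\tilde h$ with $h+1\leq\tilde h\leq h+2$. By \cite{Yau} we can solve
$$
(\omega_0+\ddb\phi)^2=A^{-2}\tilde h^2\omega^2,\qquad\sup\phi=0,
$$
where the normalizing constant satisfies $1\leq A\leq C$. By H\"older's inequality,
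$$
\tilde h^2e^F=(\tilde h^se^F)^{2/s}(e^{pF})^{(1-2/s)/p}
$$
is bounded in $L^{p'}(\omega_0^2)$, where $1/p'=2/s+(1-2/s)/p<1$. So $\phi$ is uniformly H\"older continuous. The arithmetic-geometric mean inequality gives $2+\Delta(\phi-\varphi)\geq2\tilde h/A$, and (i) holds with $b=A(\phi-\varphi)/2$.

Put $U:=1+\sup b-b$, so that $1\leq U\leq C$. Integration by parts gives $\int v^2(-\Delta U/U)\,\omega^2\leq\int|\partial v|^2\omega^2$. Hence $\int hv^2\omega^2\leq C\int(|\partial v|^2+v^2)\omega^2$, and (ii) follows by duality, taking $s=r/(r-1)$.
\end{proof}

\noindent The next lemma is a variant of the integral estimate in \cite{CC}. Its point is that a gain of $\eta$ in the power of $\tau$ costs only $\eta^2/4$ in the power of $e^F$.

\begin{lem}\label{trace}
There is $s>2$, depending only on $p$ and $q$, such that $\|\tau\|_s\leq C$.
\end{lem}

\begin{proof}
The Chern-Lu inequality reads $\Delta\log\tau\geq\tau^{-1}\langle\Ric(\omega),\omega_0\rangle_\omega-C_0\tau$, where $C_0$ depends only on $\omega_0$. On a surface,
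$$
\langle\Ric(\omega),\omega_0\rangle_\omega=S\tau-\frac{2\,\Ric(\omega)\wedge\omega_0}{\omega^2}.
$$
Fix $\eta\in(0,1)$ and a large $\lambda$, and set
$$
m:=1+\eta,\qquad\mu:=\frac{\eta^2}{4m},\qquad P:=F+\lambda\varphi,\qquad y:=\log\tau-\mu P .
$$
We have $\ddb P=\Ric(\omega_0)-\Ric(\omega)+\lambda(\omega-\omega_0)$. As soon as $\Ric(\omega_0)\leq\lambda\omega_0/2$, this gives
$$
-\Ric(\omega)\geq\ddb P-\lambda\omega,\qquad\Delta P\leq S_-+2\lambda-\lambda\tau/2 .
$$
If moreover $\mu\lambda/2\geq C_0+1$, then, since $2\omega\wedge\omega_0=\tau\omega^2$,
\begin{equation}\label{eqy}
\Delta y\geq\frac{2\,\ddb P\wedge\omega_0}{\tau\,\omega^2}+\tau-2S_--3\lambda .
\end{equation}
We integrate \eqref{eqy} against $e^{my}\omega^2$. The left side gives $-m\int e^{my}|\partial y|^2\omega^2$. For the first term on the right, note that $e^{my}/\tau=e^{\eta y-\mu P}$. Integrating by parts, completing the square and using $\omega_0\leq\tau\omega$, we obtain
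\begin{align*}
2\int\frac{e^{my}}{\tau}\,\ddb P\wedge\omega_0
&=2\,\mathrm{Re}\int\frac{e^{my}}{\tau}\,i(\mu\,\partial P-\eta\,\partial y)\wedge\bar\partial P\wedge\omega_0\\
&\geq-\frac{\eta^2}{4\mu}\int\frac{e^{my}}{\tau}\,2i\partial y\wedge\bar\partial y\wedge\omega_0
\ \geq\ -m\int e^{my}|\partial y|^2\omega^2 .
\end{align*}
The gradient terms therefore cancel. In terms of the measure $\nu:=e^{-\eta^2P/4}\omega^2$, what remains is
$$
\int\tau^{m+1}d\nu\leq\int\tau^m(2S_-+3\lambda)\,d\nu .
$$
Applying H\"older's inequality and the bound for $\varphi$, we get
\begin{equation}\label{weighted}
\int\tau^{2+\eta}e^{-\eta^2F/4}\omega^2\leq C\int(1+S_-)^{2+\eta}e^{-\eta^2F/4}\omega^2 .
\end{equation}
Since $\int e^{-F}\omega^2=\int\omega_0^2$, the right side is bounded when $(2+\eta)/q+\eta^2/4\leq1$. This holds for small $\eta$ because $q>2$.

Finally, $\int e^{(p-1)F}\omega^2\leq K$. With $\theta:=\eta^2/(4(p-1))$, H\"older's inequality and \eqref{weighted} bound $\|\tau\|_s$ for $s=(2+\eta)/(1+\theta)$. This exponent exceeds $2$ for small $\eta$.
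\end{proof}

\noindent Fix finitely many charts such that, after a translation in one of them, any given point of $X$ is the centre of a coordinate ball $D=\{|z|<1\}$. We arrange that $\omega_0$ is uniformly equivalent to the Euclidean metric near $\bar D$, and has a potential $\Phi_0$ with uniform smooth bounds there. Lebesgue measure on $D$ is denoted by $dx$.

\begin{lem}\label{moser}
Let $U'\Subset U\subset D$ be open and let $t>0$. Every locally Lipschitz function $v\geq0$ with $\Delta v\geq0$ on $U$ satisfies
$$
\sup_{U'}v\leq C_{U,U',t}\Big(\int_Uv^t\,\omega^2\Big)^{1/t}.
$$
\end{lem}

\begin{proof}
Let $\chi$ be a cutoff function in $U$ with Euclidean gradient at most $1/\delta$, where $\delta\leq1$. Then $|\partial\chi|^2\leq C\delta^{-2}\tau$. For $k\geq1$ the function $v^k$ is subharmonic, so
$$
\int|\partial(\chi v^k)|^2\omega^2\leq\int|\partial\chi|^2v^{2k}\omega^2 .
$$
Let $s>2$ be as in Lemma \ref{trace}, put $s':=s/(s-1)<2$, and fix $r\in(s',2)$. Lemmas \ref{sob} and \ref{trace} give
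$$
\|\chi^2v^{2k}\|_r\leq C\delta^{-2}\,\|\mathbf 1_{\mathrm{supp}\chi}\,v^{2k}\|_{s'} .
$$
As $r>s'$, Moser iteration proves the claim for $t=2s'$. The usual interpolation argument extends it to all $t>0$.
\end{proof}

\noindent We also need a standard fact about the Euclidean $\bar\partial$-equation. Let $\alpha$ be a $\bar\partial$-closed $(0,1)$-form in $L^1(D,dx)$. Cut $\alpha$ off outside $\{|z|\leq 7/8\}$ and convolve with the Bochner-Martinelli kernel, which is $O(|z|^{-3})$. This solves $\bar\partial\psi=\alpha$ on $\{|z|<3/4\}$ up to a smooth closed error, whose $C^k$ norms are bounded by $C_k\|\alpha\|_{L^1}$. Removing the error by the Dolbeault lemma, we obtain:
\begin{itemize}
\item[$(*)$] the equation $\bar\partial\psi=\alpha$ has a solution on $\{|z|<1/2\}$, which stays in a compact subset of $L^1(dx)$ as long as $\|\alpha\|_{L^1}$ stays bounded.
\end{itemize}
Every solution differs from the above convolution by a smooth function, and is smooth where $\alpha$ is smooth.

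\begin{lem}\label{pole}
Let $\omega$ be a smooth K\"ahler form near $0\in\mathbb C^2$, and let $H$ be a real solution of $\ddb H\wedge\omega=-4\pi^2\delta_0$. Let $f$ be a linear function and $\psi\in L^1$ a solution of $\bar\partial\psi=fB$. Then $u(z)\to|df|^2(0)$ as $z\to0$.
\end{lem}

\begin{proof}
After a linear change of coordinates and a rescaling of $f$, we may assume that $g_{j\bar k}(0)=\delta_{jk}$ and $f=z^1$. The normalization of $H$ is such that $H=|z|^{-2}+O(|z|^{-1})$ and $\partial H=\partial|z|^{-2}+O(|z|^{-2})$. By \eqref{defB},
$$
fB=z^1\,\frac{\bar z^2d\bar z^1-\bar z^1d\bar z^2}{|z|^4}+O(|z|^{-1})=-\bar\partial\Big(\frac{\bar z^2}{|z|^2}\Big)+O(|z|^{-1}).
$$
The convolution of $|z|^{-3}$ with a cutoff of $|z|^{-1}$ is $O(\log(1/|z|))$. Hence $\psi=-\bar z^2/|z|^2+O(\log(1/|z|))$, and
$$
u=\frac{|z^1|^2}{|z|^2}+\frac{|z^2|^2}{|z|^2}+o(1)=1+o(1). \qedhere
$$
\end{proof}

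\begin{proof}[Proof of Theorem \ref{main}]
Fix $\omega\in\K$, a ball $D$ as above, and a linear function $f$ of Euclidean norm one. It suffices to show that $|df|^2(0)\leq C$.

The local potential $\Phi:=\Phi_0+\varphi$ satisfies $\Delta\Phi=2$. Apply Lemma \ref{sob}(i) to a multiple of $S_-$ and add a multiple of $\Phi$. This gives a smooth function $\sigma$ on $D$, uniformly bounded in a H\"older space, with
\begin{equation}\label{barrier}
\Delta\sigma\geq S_- .
\end{equation}

\emph{The Green function.} Let $H$ solve $\ddb H\wedge\omega=-4\pi^2\delta_0$ in $D$, with $H=1$ on $\partial D$. Then $H\geq1$. Testing the equation against the difference between $\Phi$ and the harmonic extension of $\Phi|_{\partial D}$ gives $\int_DH\,\omega^2\leq C$. By Lemma \ref{moser},
\begin{equation}\label{Hbound}
H\leq C\quad\text{on}\quad \mathcal A:=\{1/8<|z|<1/2\}.
\end{equation}
Testing against $1-H^{-\epsilon}$, for $0<\epsilon<1$, gives
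$$
\int_DH^{-1-\epsilon}|\partial H|^2\omega^2=8\pi^2/\epsilon .
$$
Now apply Lemma \ref{sob}(ii) to truncations of $H^{(1-\epsilon)/2}-1$, extended by zero. It follows that $\int_DH^r\omega^2\leq C_r$ for every $r<2$.

Diagonalize $g$ at a point by a unitary change of coordinates, with eigenvalues $g_1,g_2$. The Euclidean norm of $B$ is then given by
\begin{equation}\label{normB}
|B|_E^2=g_2^2|H_1|^2+g_1^2|H_2|^2\leq C(\det g)^2\,\tau\,|\partial H|^2 .
\end{equation}
Choose $\epsilon>0$ and $r<2$ with $(1+\epsilon)/r+1/s<1$, where $s$ comes from Lemma \ref{trace}. For every Borel set $Z\subset D$, H\"older's inequality yields
\begin{equation}\label{equi}
\int_Z|B|_E\,dx\leq C\Big(\int_ZH^{1+\epsilon}\tau\,\omega^2\Big)^{1/2}\leq C\Big(\int_Z\omega^2\Big)^{\delta}\leq C\Big(\int_Zdx\Big)^{\delta'},
\end{equation}
with uniform exponents $\delta,\delta'>0$.

\emph{The subharmonic function.} Since $\bar\partial B$ is a multiple of $\delta_0$ and $f(0)=0$, the form $fB$ is $\bar\partial$-closed on all of $D$. By \eqref{equi} and $(*)$, there is a solution of $\bar\partial\psi=fB$ on $\{|z|<1/2\}$ with $\int|\psi|\,dx\leq C$. It is smooth away from $0$. Let $u$ be as in Theorem \ref{key} and put
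$$
v:=u\,e^\sigma .
$$
By Theorem \ref{key} and \eqref{barrier}, $\Delta v\geq0$ at the points $z\neq0$ where $v>0$. The same holds at the zeros of $v$, which are minima.

On $\mathcal A$ we have $v\leq C(1+|\psi|^2/\det g)$, by \eqref{Hbound} and $H\geq1$. Taking $t:=(1-1/p)/2$, we get
$$
\int_{\mathcal A}v^t\omega^2\leq C+C\int_{\mathcal A}|\psi|^{2t}(1+\det g)\,dx\leq C,
$$
because $\psi$ is bounded in $L^1(dx)$ and $\det g$ in $L^p(dx)$. Lemma \ref{moser} now gives $v\leq C$ on $\{|z|=1/4\}$.

By Lemma \ref{pole}, $v$ extends continuously to $0$, with $v(0)=e^{\sigma(0)}|df|^2(0)$. The maximum principle, applied to $v-\epsilon H$ with $\epsilon\to0$, shows that $v\leq C$ on $\{|z|\leq1/4\}$. Hence $|df|^2(0)\leq C$.
\end{proof}

\subsection*{Proof of Corollary \ref{cordist}}

The lower bound is Theorem \ref{main}. The upper bound is due to Li \cite{Li}, and we recall the argument. If $\varphi$ is bounded in $C^{2\gamma}$, integration by parts against a cutoff function gives $\int\omega\wedge\omega_0\leq C\rho^{2+2\gamma}$ over every $\omega_0$-ball of radius $\rho$. The function $d_\omega(x,\cdot)$ has squared $\omega_0$-gradient at most $C\,\tr_{\omega_0}\omega$, so Morrey's lemma bounds it in $C^\gamma$.

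By Arzel\`a-Ascoli, any sequence of such distances has a uniformly convergent subsequence. The limit obeys the same two inequalities, so it is a distance that induces the topology of $X$. \qed

\subsection*{Proof of Theorem \ref{sharp}}

After changing $K$ we may assume that $\omega_\infty=\omega_0$. We pass to subsequences freely. The potentials $\varphi_j$ are equicontinuous, so they tend to $0$ uniformly. By Theorem \ref{main}, $\omega_j\geq c\,\omega_0$.

\emph{Convergence in $L^1$.} By \eqref{barrier}, the functions $w_j:=e^{\sigma_j}/\det g_j$ are $\omega_j$-subharmonic on $D$, and they are uniformly bounded. For a fixed cutoff function $\chi$,
$$
c\int i\partial(\chi w_j)\wedge\bar\partial(\chi w_j)\wedge\omega_0\leq\int w_j^2\,i\partial\chi\wedge\bar\partial\chi\wedge\omega_j\leq C .
$$
So we may assume that $w_j$ converges almost everywhere and $\sigma_j$ uniformly. Then $e^{F_j}$ converges almost everywhere, and hence in $L^1$, being bounded in $L^p$. The limit is $1$, since the Monge-Amp\`ere operator is continuous under uniform convergence of potentials.

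Let $\lambda_j,\lambda_j'$ be the eigenvalues of $\omega_j$ with respect to $\omega_0$. We have $\int(\lambda_j+\lambda_j')\,\omega_0^2=2\int\omega_0^2$, and therefore
$$
\int_X\Big(\sqrt{\lambda_j}-\sqrt{\lambda_j'}\Big)^2\omega_0^2=2\int_X(1-e^{F_j/2})\,\omega_0^2\longrightarrow0 .
$$
Thus $\omega_j\to\omega_0$ in $L^1$, and we may assume that it converges almost everywhere.

\emph{The pointwise bound.} Let $x_j\to x$ be points and $f_j\to f$ linear functions of norm one in a chart around $x$. We must show that
\begin{equation}\label{goal}
\limsup_j|df_j|^2_{\omega_j}(x_j)\leq|df|^2_{\omega_0}(x).
\end{equation}
Translate $x_j$ to the origin. The translates of $\omega_0$ converge smoothly, and we still write $\omega_0$ for their limit. Let $H_j,B_j,\psi_j,v_j,\sigma_j$ be the objects constructed in the proof of Theorem \ref{main}.

By \eqref{normB} and $\omega_j\geq c\,\omega_0$, the Euclidean gradient of $H_j$ is at most $C|B_j|_E$. By \eqref{equi}, both are uniformly integrable. Using also $(*)$, we may assume that $H_j\to H\geq1$ and $\psi_j\to\psi$, in $L^1$ and almost everywhere, and that $\sigma_j\to\sigma$ uniformly.

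Uniform integrability and Egorov's theorem give $\partial H_j\wedge(\omega_j-\omega_0)\to0$ in $L^1$. Hence $B_j$ converges as a current to the form $B$ built from $H$ and $\omega_0$. Passing to the limit in the equations, we obtain
$$
\ddb H\wedge\omega_0=-4\pi^2\delta_0,\qquad\bar\partial\psi=fB .
$$
So $v_j\to v:=ue^\sigma$ almost everywhere, where $u$ is built from $\omega_0,H,f,\psi$. By Lemma \ref{pole}, $v$ is continuous at $0$, with $v(0)=e^{\sigma(0)}|df|_{\omega_0}^2(0)$.

Given $M>v(0)$, choose $\rho<1/8$ such that $v<M$ on $\{|z|\leq2\rho\}$. On $\{0<|z|<2\rho\}$ the functions $(v_j-M)_+$ are $\omega_j$-subharmonic, are uniformly bounded, and tend to $0$ almost everywhere. Their integrals against $\omega_j^2$ therefore tend to $0$. By Lemma \ref{moser} they tend to $0$ uniformly on $\{|z|=\rho\}$. The maximum principle gives $\limsup v_j(0)\leq M$, which proves \eqref{goal}.

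\emph{Distances.} We now know that $d_{\omega_j}\geq(1-o(1))\,d_{\omega_0}$. For the opposite inequality, foliate a thin tube around a minimizing $\omega_0$-geodesic from $x$ to $y$ by nearby curves. By the $L^1$ convergence, their average $\omega_j$-length tends to their average $\omega_0$-length. By Corollary \ref{cordist}, their endpoints are close to $x$ and $y$ for $d_{\omega_j}$, uniformly in $j$. Shrinking the tube gives $\limsup d_{\omega_j}(x,y)\leq d_{\omega_0}(x,y)$. The convergence is uniform because the $d_{\omega_j}$ are equicontinuous. \qed

\subsection*{Proof of Corollary \ref{corcsck}}

The function $S(\omega_j)-\bar S$ has mean zero, so $\int|S(\omega_j)-\bar S|\,\omega_j^2\to0$. Let $\mathrm M$ be the Mabuchi K-energy. By \cite{BB}, it is convex along the weak geodesic from $\varphi_j$ to $0$. Moreover its initial slope is at least $-\int\dot\varphi\,(S(\omega_j)-\bar S)\,\omega_j^2$, where the initial velocity satisfies $|\dot\varphi|\leq\sup|\varphi_j|\leq C$. Hence $\mathrm M(\varphi_j)\leq\mathrm M(0)+o(1)$.

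Every subsequence has a further subsequence along which $\varphi_j$ converges uniformly, say to $\varphi$. On the space of finite energy potentials, $\mathrm M$ is lower semicontinuous and is minimized by the cscK potential $0$ \cite{BDL1}. So $\varphi$ is a minimizer as well. By \cite{BDL2}, when a cscK metric exists, every finite energy minimizer is smooth and defines the pull-back of that metric by an automorphism. Theorem \ref{sharp} now shows that $d_{\omega_j}$ converges uniformly along the subsequence to a distance isometric to $d_{\omega_0}$. \qed

\subsection*{Proof of Proposition \ref{fails}}

We shorten $\xi$ repeatedly, at smaller and smaller scales. On $\mathbb C^n$ let
$$
w(z):=(1+|z-2e_1|^2)^{-1/2},\qquad\Delta_E:=\sum_k\partial_k\partial_{\bar k}.
$$
Direct computation gives $w_{1\bar1}(0)=\frac12\,5^{-5/2}=:\theta>0$ and
$$
16\,\Delta_E^2w=3(2n-3)(2n-5)\,w^5+30(2n-5)\,w^7+105\,w^9 .
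$$
In particular $\Delta_E^2w\geq c_n(1+|z|)^{-5}$ when $n\geq3$.

Let $\omega$ be any K\"ahler form. Choose coordinates centred at the base point of $\xi$, with $g_{j\bar k}(0)=\delta_{jk}$ and with $\xi$ along the $z^1$-axis. Let $\chi$ be a cutoff function supported in $\{|z|<\rho\}$ and equal to $1$ on $\{|z|\leq\rho/2\}$. For $0<r\ll\rho$ put
$$
\phi:=-\kappa r^2\chi(z)\,w(z/r),\qquad\omega':=\omega+\ddb\phi,\qquad\ell:=r+|z| .
$$
On $\{|z|\geq\rho/2\}$ we have $\phi\to0$ in $C^4$ as $r\to0$. On $\{|z|\leq\rho/2\}$ we have $|\nabla^k\phi|\leq C_n\kappa r^3\ell^{-1-k}$ for $k\leq4$. Thus, if $\kappa$ is at most a dimensional constant $\kappa_n$ and $\rho$, $r/\rho$ are small,
$$
\omega/2\leq\omega'\leq2\omega,\qquad|\xi|^2_{\omega'}=(1-\kappa\theta)\,|\xi|_\omega^2 .
$$
On $\{|z|\leq\rho/2\}$, the coordinate formula for the scalar curvature gives
\begin{align*}
\big|S(\omega')-S(\omega)+\Delta_E^2\phi\big|
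&\leq C_n\big(|\nabla^2\phi||\nabla^4\phi|+|\nabla^3\phi|^2\big)\\
&\qquad+C_\omega\big(|z||\nabla^4\phi|+|\nabla^3\phi|+|\nabla^2\phi|\big)\\
&\leq(C_n\kappa+C_\omega\ell)\,\kappa r^3\ell^{-5}.
\end{align*}

If $n\geq3$, then $-\Delta_E^2\phi\geq c_n\kappa r^3\ell^{-5}$ on this ball. Decrease $\kappa_n$, and then choose $\rho$ small depending on $\omega$. We obtain $S(\omega')\geq S(\omega)$ on the ball, and hence $S(\omega')\geq S(\omega)-o(1)$ on $X$ as $r\to0$. Starting from $\omega_0$, perform $N=j$ such steps with $\kappa=\kappa_n$, losing at most $j^{-2}$ in each. This gives (a).

If $n=2$, then $|S(\omega')-S(\omega)|\leq C\kappa r^3\ell^{-5}$ on the ball, with an absolute constant $C$ once $\rho$ is small. The function $r^3\ell^{-5}$ is bounded in $L^2$ by an absolute constant, and it tends to $0$ in $L^1$ as $r\to0$. Hence
$$
\int_XS(\omega')^2\omega'^2\leq\int_XS(\omega)^2\omega^2+C\kappa^2+o(1).
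$$
Perform $N=j^2$ steps with $\kappa=\kappa_2/j$, keeping each error term below $j^{-2}$. This gives (b).

In both cases $|\xi|^2_{\omega_j}=(1-\kappa\theta)^N|\xi|^2_{\omega_0}\to0$ and $\omega_j\leq2^N\omega_0$. All the steps can be carried out inside a ball of $\omega_0$-volume at most $2^{-nNj}/j$. Then $\omega_j\to\omega_0$ as currents, and $\omega_j^n/\omega_0^n$ is bounded in every $L^p$. \qed

\end{document}
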